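# Minimal generating sets of groups of Lie type, and a linear form of Dennis's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m(G)$ be the largest size of a minimal generating set of a finite group $G$. For a finite simple group $S$ of Lie type of BN-rank $r$ over $\mathbb F_{p^f}$, we prove that $m(S)=2r+\omega(f)+O(1)$, with an absolute implied constant. We deduce that every finite group satisfies $m(G)\le c\sum_\ell d(G_\ell)$, where $G_\ell$ is a Sylow $\ell$-subgroup. In both problems the best previous upper bound was a polynomial of degree ten.

## 1. Introduction

A generating set of a finite group $G$ is *minimal* if no proper subset generates $G$, and $m(G)$ is the largest size of such a set. Let $d(G)$ be the least size of a generating set, and put $\delta(G)=\sum_{\ell\text{ prime}}d(G_\ell)$. Let $\omega(f)$ be the number of distinct primes dividing $f$.

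### Previous results

Whiston [Wh] proved that $m(\mathrm{Sym}(n))=n-1$ and $m(\mathrm{Alt}(n))=n-2$. Whiston and Saxl [WS] proved that $m(\mathrm{PSL}_2(p^f))\le\max(6,\omega(f)+2)$.

Dennis conjectured that $m(G)\le\delta(G)$ for every finite group. Lucchini, Moscatiello and Spiga [LMS] proved this for soluble groups. They disproved it in general by showing that $\delta(\mathrm{Sym}(n))=(\ln 2+o(1))n$, and they conjectured a polynomial bound instead.

Harper [Ha] proved their conjecture in the form $m(G)\le10^{10}\delta(G)^{10}$. His main step is the bound
$$m(G)\le 10^5(\bar r+\omega(f))^{10}$$
for almost simple groups of Lie type of untwisted rank $\bar r$ over $\mathbb F_{p^f}$. He also gave a linear lower bound. To our knowledge these upper bounds have not been improved. Cohen and Vigdorovich [CV] recently transferred the Lie type bound to compact and algebraic groups.

### New results

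Throughout, $r$ is the rank of the BN-pair and $\bar r$ is the rank of the ambient algebraic group. For example, $r=n-1$ for $\mathrm{PSL}_n(q)$ and $r=\lfloor n/2\rfloor$ for $\mathrm{PSU}_n(q)$. The parameter $q=p^f$ is the one in the usual names $\mathrm{PSU}_n(q)$, ${}^3D_4(q)$, ${}^2B_2(q)$ and so on.

**Theorem A.** *There is an absolute constant $c$ such that every finite simple group $S$ of Lie type of BN-rank $r$ over $\mathbb F_{p^f}$ satisfies*
$$|m(S)-2r-\omega(f)|\le c.$$
*If $r$ is sufficiently large, then $m(S)\le 2r+\omega(f)+16$.*

By Lemma 2.1 below, it follows that $m(G)=O(r+\omega(f))$ for every almost simple group $G$ with socle $S$. The lower bound $2\bar r+\omega(f)$ in [Ha, Proposition 3.2] comes from a construction for untwisted groups. Theorem A shows that for unitary groups $\bar r$ must be replaced by $r$.

**Theorem B.** *There is an absolute constant $c$ such that every finite group $G$ satisfies*
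$$m(G)\le c\,\delta(G).$$
*Moreover, for each $\varepsilon>0$ there is $N$ with the following property. If the order of each nonabelian composition factor of $G$ has at least $N$ prime divisors, then $m(G)\le(1/\ln2+\varepsilon)\,\delta(G)$. If in addition none of these factors is alternating, then $m(G)\le\delta(G)$.*

Thus Dennis's conjecture is true up to a constant factor. The symmetric groups show that the exponent $1$ and the constant $1/\ln 2$ are best possible.

The *product replacement graph* $\Gamma_t(S)$ has the generating $t$-tuples of $S$ as vertices. An edge multiplies one entry, on either side, by another entry or its inverse.

**Corollary C.** *There is an absolute constant $c$ such that the following hold.*

1. *If $S$ is a finite simple group of Lie type of BN-rank $r$, over any finite field, then $\Gamma_t(S)$ is connected for all $t\ge2r+c$.*
2. *In a connected simple complex algebraic group of rank $r$, the largest size of a finite minimal Zariski-generating set lies between $2r$ and $2r+c$. The upper bound also holds for topological generation of the compact form.*

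Wiegold's conjecture predicts (1) for $t\ge3$. The published bound independent of the field, due to Avni and Garion [AG], is at least exponential in $r$. (We recall an unpublished improvement being attributed to Nikolov, but have not seen it.) Part (2) replaces the bound $10^5r^{10}$ of [CV].

The proofs use the classification of finite simple groups. We do not compute the constants $c$.

### Method

Given generators of a classical group of dimension $n$, we select a subset in stages. Put $\kappa=2$ for linear groups and $\kappa=1$ otherwise, so that $\kappa n\approx 2r$. With $\kappa n+O(1)$ elements we generate an irreducible subgroup (§3), then a primitive subgroup (§4), and then a subfield subgroup (§§5–6). A further $\omega(f)$ elements generate the whole group (§7). Theorem B follows from a reduction to simple groups that preserves the constant (§8).

## 2. Preliminaries

We write $\log$ for $\log_2$, and all implied constants are absolute. Let $k=\overline{\mathbb F}_p$. Subalgebras contain $1$. The *envelope* of a group on a module $M$ is the linear span of its image in $\mathrm{End}(M)$. Groups with the same envelope have the same invariant subspaces. We often use $m(G)\le\log|G|$.

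The first lemma is a variant of arguments in [Wh] and [Lu].

**Lemma 2.1.** *Let $G=\langle X\rangle$ be finite and $N\trianglelefteq G$. Choose $Y\subseteq X$ with $|Y|\le m(G/N)$ and $G=\langle Y\rangle N$. For $Z\subseteq X$ put $N_Z=\langle Y,Z\rangle\cap N$. Then $\bigcup_{x\in X}N_{\{x\}}$ generates $N$, and any $t$ elements of this union lie in some $N_Z$ with $|Z|\le t$. In particular,*
$$m(G)\le m(G/N)+m(N).$$

*Proof.* Put $H=\langle Y\rangle$, and let $K$ be the subgroup generated by the union. Then $H$ normalises every $N_Z$, and hence $K$. Since $x\in HN_{\{x\}}$ for all $x\in X$, we have $G=HK$. So $N=(H\cap N)K=K$. The rest is immediate. ∎

**Lemma 2.2.** *Let $H\le \mathrm{GL}(V)$ be irreducible, where $V=k^n$. A subalgebra $B$ of $\mathrm{End}(V)$ normalised by $H$ is isomorphic to $M_a(k)^b$, and its simple modules all have the same multiplicity $c$ in $V$, with $abc=n$. A chain of such subalgebras has length at most $2\log n$.*

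*Proof.* The subspace $\mathrm{rad}(B)V$ is proper and $H$-invariant, so $B$ is semisimple. The group $H$ permutes the $B$-isotypic components of $V$ transitively. This gives the first assertion.

If $B\subseteq B'$, then $a\mid a'$. The same observation for the centralisers gives $c'\mid c$. Hence $\dim B=na/c$ divides $\dim B'$, which gives the second assertion. ∎

We now list the main results that we quote.

**(F1)** Every $P\le\mathrm{Sym}(b)$ has $m(P)\le b-1$ [Wh]. If $P$ is primitive and does not contain $\mathrm{Alt}(b)$, then $|P|<50\,b^{\sqrt b}$ [Ma].

**(F2)** (Scott's lemma.) A subdirect product of nonabelian simple groups is a direct product of full diagonal subgroups, one for each part of a partition of the factors.

Let $\mathbf G$ be a simple algebraic group of adjoint type over $k$. When $p=2$ we use type $C$ in place of type $B$. For a Steinberg endomorphism $\tau$, let $\mathbf G^\tau$ be its fixed group and put $\mathbf G(\tau)=O^{p'}(\mathbf G^\tau)$. The quotient $\mathbf G^\tau/\mathbf G(\tau)$ is abelian of order at most $\bar r+1$.

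Define $q_\tau$ by $|\mathbf G^\tau|_p=q_\tau^{\,\nu}$, where $\nu$ is the number of positive roots. Then $q_\tau$ is a power of $p$, or of $\sqrt p$ in the Suzuki and Ree cases. We have $q_{\tau^j}=q_\tau^j$ and $\mathbf G^{\tau^i}\cap\mathbf G^{\tau^j}=\mathbf G^{\tau^{\gcd(i,j)}}$. Therefore $\mathbf G(\tau^i)\le\mathbf G^{\tau^j}$ if and only if $i\mid j$.

Call $\mathbf G(\tau)$ *generic* if its order exceeds an absolute constant $c_0$. We choose $c_0$ to exclude the finitely many nonsimple groups, exceptional isomorphisms, exceptional multipliers and exceptions to (F3).

**(F3)** [BGL, Theorem 1] If $\mathbf G(\tau)$ is generic and $K$ is a finite subgroup of $\mathbf G$ containing it, then $\mathbf G(\tau^j)\le K\le\mathbf G^{\tau^j}$ for some $j$. We call $j$ the *level* of $K$ over $\tau$.

**(F4)** [GLS, §§2.2, 2.5] A generic group determines $\mathbf G$. Let $\mathcal A$ be the group of abstract automorphisms of $\mathbf G$ generated by its bijective algebraic endomorphisms. Every isomorphism between generic groups $\mathbf G(\tau)$ and $\mathbf G(\tau')$ is induced by an element of $\mathcal A$. The pointwise stabiliser of $\mathbf G(\tau)$ in $\mathcal A$ is $\langle\tau\rangle$. In particular, $C_{\mathbf G}(\mathbf G(\tau))=1$.

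**(F5)** [LP, Theorem 0.5] For each irreducible root system there is a representation $\rho$ of the adjoint group, defined over $\mathbb Z$, with the following property for all $p$. If a finite subgroup $K\le\mathbf G$ has the same invariant subspaces in $\rho$ as $\mathbf G$, then $(\mathbf G^\tau)'\le K\le\mathbf G^\tau$ for some Steinberg endomorphism $\tau$.

For the last two facts, let $T$ be a finite nonabelian simple group. Let $U$ be a nontrivial irreducible projective representation of $T$ over $k$, of dimension $a$. Call $U$ *natural* if $T$ is classical in characteristic $p$ and $U$ is its natural module over $k$, up to an automorphism of $T$.

**(F6)** (Steinberg; see [KL, §5.4].) Let $T$ be generic over $\mathbb F_{p^f}$. Then $U$ is the restriction of a module $\bigotimes_{i=1}^tL(\lambda_i)^{(p^{e_i})}$ for the simply connected algebraic group, with nonzero restricted weights $\lambda_i$ and $0\le e_1<\dots<e_t<f$. This expression is unique, with the usual convention on weights for Suzuki and Ree groups.

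Here $t\le\log a$. The field automorphisms form a group of order at most $3f$ and index $O(\bar r)$ in $\mathrm{Out}(T)$, and they translate the set $\{e_i\}$ modulo $f$. So the stabiliser of $U$ in $\mathrm{Out}(T)$ satisfies
$$|\mathrm{Out}_U(T)|=O(\bar r\log a).\tag{1}$$

**(F7)** [KL, §§5.3, 5.4]

- If $T=\mathrm{Alt}(d)$ with $d\ge9$, then $d\le a+2$.
- If $T$ is neither alternating nor generic of characteristic $p$, then $\log|T|=O(\log^2a)$.
- If $T$ is generic of characteristic $p$, then $\bar r\le a$. Moreover $\bar r=O(\sqrt a)$ unless $U$ is natural.
- For a classical group of large dimension in characteristic $p$, the natural module has the least possible dimension $a$.

## 3. Irreducibility

Let $G=\langle X\rangle$ be finite, and let $V$ be a simple $kG$-module of dimension $n$. Fix an automorphism of $k$. For a module $M$ of any subgroup of $G$, let $M^\dagger$ be its dual twisted by this automorphism. Let $\kappa\in\{1,2\}$, where $\kappa=1$ is allowed only if $V\cong V^\dagger$.

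**Proposition 3.1.** *Some subset of $X$ of size at most $\kappa n+4$ generates a subgroup that is irreducible on $V$.*

For $\kappa=2$ this follows from Laffey's bound $2n-1$ for generating sets of matrix algebras [La, BF]. We need the factor of two that duality saves, and our proof covers both cases.

For $Y\subseteq X$, a *$Y$-module* means a $k\langle Y\rangle$-module. Write $\mathrm{len}_Y$ for composition length and $[M:L]$ for composition multiplicity. A *step* from $Y$ is a pair $(Z,M)$ such that $Z\subseteq X$, the module $M$ is a $(Y\cup Z)$-composition factor of $V$, and
$$j:=\mathrm{len}_Y(M)\ge2.$$
If $V$ is not $Y$-simple, then $(X,V)$ is a step.

**Lemma 3.2.** *If $V$ is not $Y$-simple, there is a step with $|Z|\le j+1$.*

*Proof.* Choose a step with $Z$ minimal. For $z\in Z$, let $U_z$ be a simple $(Y\cup Z\setminus\{z\})$-submodule of $M$. By minimality, $U_z$ is $Y$-simple. So $U_z\ne M$, and $U_z$ is not $z$-invariant.

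If the sum of the $U_z$ is direct, then $|Z|\le j$. Otherwise, choose a minimal $J\subseteq Z$ such that the sum $M'=\sum_{y\in J}U_y$ is not direct. For each $z\in J$, the $Y$-simplicity of $U_z$ gives
$$M'=\bigoplus_{y\in J\setminus\{z\}}U_y.$$
Hence $M'$ is invariant under every element of $Z$. Thus $M'=M$ and $|J|=j+1$.

Suppose that $z\in Z\setminus J$. All the $U_y$ with $y\in J$ are $(Y\cup\{z\})$-modules. By the minimality of $J$, each of them projects nontrivially to each of the others in the decompositions above. So they are isomorphic, and $M\cong U\otimes k^j$ with $Y\cup\{z\}$ acting on the first factor only. Since $U$ is $Y$-simple, every $Y$-submodule of $M$ has the form $U\otimes Q$, and so is $z$-invariant. This is false for $U_z$. Therefore $Z=J$. ∎

**Lemma 3.3.** *Let $L\ne V$ be a $Y$-composition factor of $V$. There is a step with $[M:L]\ge1$ and $|Z|\le j-1+[M:L]$.*

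*Proof.* Choose $Z$ minimal among steps with $[M:L]\ge1$. It suffices to find $Z'\subseteq Z$ of size at most $j-1+[M:L]$ such that some simple $(Y\cup Z')$-quotient of $M$ involves $L$ and is not $Y$-simple. Minimality then gives $Z'=Z$.

Let $e\in k\langle Y\rangle$ be a primitive idempotent belonging to $L$, so that $\dim eQ=[Q:L]$ for every $Y$-module $Q$. Choose $0\ne u\in eM$. Adjoin elements of $Z$ to $Y$ one at a time, each time enlarging the submodule generated by $u$. This gives $Z_1\subseteq Z$ with $|Z_1|\le j-1$ such that $u$ generates $M$ as a $(Y\cup Z_1)$-module. Every simple quotient $Q$ of this module has $eQ\neq0$, so it involves $L$. If some such $Q$ is not $Y$-simple, we are done.

Otherwise every such $Q$ has $\dim eQ=1$. A homomorphism $M\to Q$ is determined by the image of $u$ in $eQ$. So distinct maximal submodules have nonisomorphic quotients, and there are at most $[M:L]$ maximal submodules. They are nonzero, since $j\ge2$.

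For each maximal submodule, adjoin to $Z_1$ an element of $Z$ that does not preserve it. Call the result $Z'$. A maximal $(Y\cup Z')$-submodule is properly contained in a maximal $(Y\cup Z_1)$-submodule, so its quotient is as required. ∎

*Proof of Proposition 3.1.* Assume $n\ge2$. We start with $Y=\varnothing$ and repeatedly replace $Y$ by $Y\cup Z$ for a step $(Z,M)$. Put
$$\Phi(Y)=|Y|+\kappa\,\mathrm{len}_Y(V),$$
so that $\Phi(\varnothing)=\kappa n$.

Define $w(M)=[V:M]$ if $\kappa=1$ and $M\cong M^\dagger$, and $w(M)=2[V:M]$ otherwise. When $\kappa=1$, the modules $M$ and $M^\dagger$ have the same multiplicity in $V$ and the same $Y$-length. So in all cases a step increases $\Phi$ by at most
$$|Z|-w(M)(j-1).$$

*Stage 1.* Take steps from Lemma 3.2 until one has $[V:M]\le2$. The earlier steps do not increase $\Phi$, because $j+1\le3(j-1)$. The last step increases it by at most $2$.

*Stage 2.* Let $L$ be the module produced by the latest step. While $L\ne V$ and $w(L)\ge2$, take a step from Lemma 3.3 and replace $L$ by $M$. This increases $\Phi$ by at most
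$$[M:L]-(w(M)-1)(j-1).$$
Since $[V:M][M:L]\le[V:L]\le2$, we have $[M:L]=1$ except in at most one step, where $[M:L]=2$. Also $w(M)=1$ can occur only in the last step. So this stage increases $\Phi$ by at most $3$.

*Stage 3.* Now $\Phi(Y)\le\kappa n+5$. If $L=V$, then $|Y|\le\kappa n+4$ and we are done. Otherwise $\kappa=1$, $[V:L]=1$ and $L\cong L^\dagger$.

Let $e$ be a primitive idempotent belonging to $L$, and let $u$ span $eV$. Adjoin at most $\mathrm{len}_Y(V)-1$ elements to $Y$ so that $u$ generates $V$. The resulting set $Y'$ has size at most $n+4$, and no proper $Y'$-submodule of $V$ involves $L$. Hence a simple $Y'$-quotient $Q$ of $V$ involves $L$. The simple module $Q^\dagger$ embeds in $V^\dagger\cong V$ and involves $L^\dagger\cong L$. So it is all of $V$. ∎

## 4. Primitivity

Keep the notation of §3, with $G\le\mathrm{GL}(V)$. A *system* for a subgroup is a decomposition $V=V_1\oplus\dots\oplus V_b$ into $b\ge2$ nonzero blocks that the subgroup permutes. A subgroup is *primitive* if it is irreducible and has no system.

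**Lemma 4.1.** *Suppose that $G$ is primitive and $H_0\le G$ is irreducible. Then $H_0$ together with some $O(\sqrt n\log^4n)$ elements of $X$ generates a primitive group.*

*Proof.* If $H_i$ is imprimitive, choose a system for it with the least possible number $b_i$ of blocks. Let $D_i$ be the algebra spanned by the projections onto these blocks. Choose $x_i\in X$ not normalising $D_i$, and put $H_{i+1}=\langle H_i,x_i\rangle$. We bound the number of steps.

The sequence $b_i$ is nondecreasing. Divide the indices into at most $\log n$ intervals according to the value of $\lfloor\log b_i\rfloor$, and fix one interval $I$. For $i\le j$ in $I$, the group $H_i$ acts primitively on the blocks of $D_j$. Otherwise $H_i$ would have a system with at most $b_j/2<b_i$ blocks.

For $i\in I$, let $B_i$ be the algebra generated by the $D_j$ with $j\in I$ and $j\ge i$. These algebras form a chain and are normalised by $H_0$. By Lemma 2.2, $I$ divides into $O(\log n)$ intervals $[u,v]$ on which $B_i$ has a constant value $B$. By the same lemma, $B$ is generated by a family $(D_j)_{j\in J}$, where $J\subseteq I$, $\min J\ge v$ and $|J|\le2\log n$.

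Consider the action $\pi:H_v\to\prod_{j\in J}\mathrm{Sym}(b_j)$. Its kernel centralises $B$. For $u\le i<v$, the algebra $D_i\subseteq B$ is normalised by $H_i\ker\pi$ but not by $H_{i+1}$. Therefore
$$\pi(H_u)<\pi(H_{u+1})<\dots<\pi(H_v).$$

Let $P_{ij}$ be the projection to coordinate $j$ of the subgroup of $\pi(H_i)$ that is trivial in all earlier coordinates. Then $|\pi(H_i)|=\prod_j|P_{ij}|$, and $P_{ij}\le P_{i+1,j}$. Each $P_{ij}$ is normal in a primitive group. By (F1), it either contains $\mathrm{Alt}(b_j)$ or has order less than $50n^{\sqrt n}$. So for fixed $j$ it takes $O(\sqrt n\log n)$ values. Thus $v-u=O(\sqrt n\log^2n)$, and summing over the intervals proves the lemma. ∎

The cost in Lemma 4.1 is unbounded. The next lemma shows that it only has to be paid when irreducibility was obtained cheaply.

**Lemma 4.2.** *Let $Y\subseteq G$ be minimal subject to $H=\langle Y\rangle$ being irreducible. Let $N\trianglelefteq H$, and let $a$ be the dimension of a simple $N$-submodule of $V$. Then*
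$$|Y|\le m(H/N)+2a+4+\log n.$$

*Proof.* Apply Lemma 2.1 to obtain $Y_0\subseteq Y$ with $H=\langle Y_0\rangle N$, and the corresponding subgroups $N_Z$. By Clifford's theorem, $V$ is $N$-semisimple and $\langle Y_0\rangle$ permutes its distinct constituents $U_1,\dots,U_t$ transitively.

By Proposition 3.1 there is $Z\subseteq Y$ with $|Z|\le2a+4$ such that $N_Z$ is irreducible on $U_1$. Since $\langle Y_0\rangle$ normalises $N_Z$, the group $N_Z$ is irreducible on every $U_i$.

Isomorphism over $N_Z$ partitions the $U_i$ into classes of equal size. The envelope of $N_Z$ on $V$ has dimension $a^2$ times the number of classes. If it is smaller than the envelope of $N$, we can enlarge it by adding one element to $Z$, and this at least doubles the number of classes. After at most $\log n$ additions the envelopes agree. Then $\langle Y_0,Z\rangle$ is irreducible, so $Y=Y_0\cup Z$. ∎

**Proposition 4.3.** *If $G$ is primitive and $n$ is sufficiently large, then some subset of $X$ of size at most $\kappa n+12$ generates a primitive group.*

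*Proof.* By Proposition 3.1, choose $Y\subseteq X$ with $|Y|\le\kappa n+4$, minimal subject to $H=\langle Y\rangle$ being irreducible. If $|Y|\le0.9n$, use Lemma 4.1. So assume that $|Y|>0.9n$.

Suppose that $H$ has a system with $b$ blocks, where $3\le b\le n/2$. Apply Lemma 4.2 to the kernel of the action on the blocks. With (F1), this gives
$$|Y|\le b+2n/b+3+\log n\le 2n/3+O(\log n),$$
a contradiction. So every system for $H$ has $2$ or $n$ blocks.

*There are at most seven systems with two blocks.* For such a system, the two blocks are simple modules for their stabiliser, and they are nonisomorphic by Frobenius reciprocity. So the system is determined by the associated homomorphism $H\to\mathbb Z/2$. Eight systems would therefore give four linearly independent homomorphisms.

Let $N_i$ be the intersection of the kernels of the first $i$ of these, with $N_0=H$. The projection onto a block of the $i$-th system commutes with $N_i$ but not with $N_{i-1}$. Hence $\dim\mathrm{End}_{N_4}(V)\ge5$, and the semisimple $N_4$-module $V$ has length at least $3$. Lemma 4.2 gives $|Y|\le2n/3+O(\log n)$, a contradiction.

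We can thus adjoin at most seven elements of $X$ to $H$ to obtain a group $K$ all of whose systems consist of $n$ lines. It suffices to show that $K$ has at most one system, since one further element of $X$ will then destroy it.

Let $\Sigma$ be a system for $K$. Then $K$ acts primitively on $\Sigma$, as there is no coarser system. By Lemma 4.2, the permutation group $H^\Sigma$ has $m(H^\Sigma)\ge0.8n$. So $|K^\Sigma|\ge2^{0.8n}$, and (F1) gives $K^\Sigma\ge\mathrm{Alt}(n)$. The kernel $A$ of this action is abelian, so it is the soluble radical of $K$.

Suppose that $A$ is scalar. Then the last term $T$ of the derived series of $K$ is $\mathrm{Alt}(n)$ or its double cover. The stabiliser in $T$ of a line of $\Sigma$ is perfect, so $V$ is a transitive permutation module for $T$. Its one-dimensional space of fixed vectors is $K$-invariant, which is impossible.

So $A$ is not scalar, and its weight spaces form a system for $K$. This system has $n$ blocks and therefore equals $\Sigma$. Hence $K$ determines $\Sigma$. ∎

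## 5. Subfield subgroups

Let $S=\mathbf G(\sigma)$ be generic. A *subfield subgroup* of $S$ is a subgroup of $S$ that contains a generic group $\mathbf G(\tau)$, for some Steinberg endomorphism $\tau$ of the same group $\mathbf G$. By (F3) and (F4), it is almost simple, with abelian quotient by its socle.

Let $m_0(S)$ be the least integer such that every generating set of $S$ has a subset of size at most $m_0(S)$ that generates a subfield subgroup. Our goal is to prove $m_0(S)\le2r+O(1)$.

Given a generic group $\mathbf G(\tau)$, fix a $\tau$-stable maximal torus in a $\tau$-stable Borel subgroup. Let $\mathbf X$ be the product of the highest root subgroup and its image under $\tau$. Then $\mathbf X$ is $\tau$-stable. It is isomorphic to $k^2$ in the Suzuki and Ree cases and to $k$ otherwise, and $|\mathbf X^{\tau^j}|=q_\tau^{\,j\dim\mathbf X}$. Comparing levels in (F3) gives
$$\langle\mathbf G(\tau),\mathbf X^{\tau^j}\rangle=\mathbf G(\tau^j).\tag{2}$$

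The use of Larsen and Pink's theorem in the next lemma follows Avni and Garion [AG].

**Lemma 5.1.** *For each fixed root system, $m_0(S)$ is bounded.*

*Proof.* We may assume that $q$ is large. Take $\rho$ from (F5), and define $\mathbf X$ using $\sigma$. Let $Q$ be an $S$-invariant subspace in $\rho$. Its stabiliser in $\mathbf X$ is defined by equations of bounded degree.

No nonzero polynomial of bounded degree vanishes on $\mathbf X^\sigma$. This is clear if $\mathbf X\cong k$. If $\mathbf X\cong k^2$, then in suitable coordinates $\mathbf X^\sigma=\{(u,u^\theta):u\in\mathbb F_q\}$ with $\theta=\sqrt{pq}$. Substituting $(u,u^\theta)$ gives a nonzero polynomial in $u$ of degree less than $q$.

So $\mathbf X$ stabilises $Q$. By (2), so does every $\mathbf G(\sigma^j)$, and hence so does $\mathbf G$.

From any generating set of $S$, we can select at most $(\dim\rho)^2$ elements that generate a subgroup with the same envelope in $\rho$ as $S$. Boundedly many more make its order exceed $c_0(\bar r+1)$. By (F5) it is then a subfield subgroup. ∎

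**Lemma 5.2.** *Let $U$ be a nontrivial irreducible projective representation of $S$ over $k$, of dimension $a$. Along any chain of simple subfield subgroups of $S$, the envelope on $\mathrm{End}(U)$ takes $O(\log^3a)$ values.*

*Proof.* Let $\mathbf G(\tau)$ be the smallest member of the chain. The other members have the form $\mathbf G(\tau^j)$. Write $U$ as in (F6). The action of $\mathbf X$ on $\mathrm{End}(U)$ factors as
$$\mathbf X\longrightarrow\mathbf X^t=k^N\xrightarrow{\ \psi\ }\mathrm{GL}(\mathrm{End}(U)).$$
Here the first map applies the $t$ Frobenius twists, $\psi$ comes from the untwisted modules $L(\lambda_i)$, and $N\le2\log a$.

A root element $x_\alpha(u)$ acts on $L(\lambda_i)$ by a polynomial in $u$ of degree at most $\max_\mu|\langle\mu,\alpha^\vee\rangle|$, where $\mu$ runs over the weights. Restriction to the simple root subgroups $\mathrm{SL}_2$ shows that each coefficient of $\lambda_i$ is less than $a$. Also $\bar r\le a$. So $\psi$ is a polynomial map of degree at most some $d=a^{O(1)}$.

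Let $A_j$ be the envelope of $\mathbf G(\tau^j)$. Then $\psi^{-1}(A_j)$ is a closed subgroup of $k^N$ defined by equations of degree at most $d$. By Bézout's inequality it has at most $d^N$ components. A chain of such subgroups has at most $(N+1)(1+N\log d)=O(\log^3a)$ members.

Finally, suppose that $i\mid j$ and $\psi^{-1}(A_i)=\psi^{-1}(A_j)$. Then $A_i$ contains the image of $\mathbf X^{\tau^j}$, and (2) gives $A_i=A_j$. ∎

The next proposition allows an induction that does not pay $\omega(f)$ once for each simple factor.

**Proposition 5.3.** *Let $E=S_1\times\dots\times S_s$ be a product of generic groups of characteristic $p$. Let $U_i$ be a nontrivial irreducible projective representation of $S_i$ over $k$, and let $U=\bigotimes_iU_i$ have dimension $a$. Every generating set $X$ of $E$ has a subset of size at most*
$$\sum_im_0(S_i)+O(\log^3a)$$
*that generates a subgroup with the same envelope on $\mathrm{End}(U)$ as $E$.*

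*Proof.* Let $\pi_i$ be the projections. First choose at most $\sum m_0(S_i)$ elements, generating a group $K$ such that each $\pi_i(K)$ is a subfield subgroup. We will enlarge $K$. At each stage, $K_i$ denotes the socle of $\pi_i(K)$.

*Separating the factors.* Call $i\ne j$ *linked* in a subgroup if $\pi_i$ and $\pi_j$ have the same kernel on it. We claim that for each pair $i\neq j$ there are $x,y\in X$ such that $i,j$ are not linked in $\langle K,x,y\rangle$.

Suppose not. Then $K_i\cong K_j$, so by (F4) we may identify the two ambient algebraic groups. For $Z\subseteq X$, put
$$\Theta_Z=\{\gamma\in\mathcal A:\ \gamma\pi_i=\pi_j\text{ on }\langle K,Z\rangle\}.$$
If $|Z|\le2$, this set is nonempty. Indeed, linking gives an isomorphism between the two projections of $\langle K,Z\rangle$. By (F4), some $\gamma\in\mathcal A$ agrees with it on the socle. Then $\gamma$ agrees with it everywhere, because the socles have trivial centraliser.

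By (F4), $\Theta_\varnothing$ is a coset of a cyclic group, and the sets $\Theta_{\{x\}}$ are cosets of subgroups inside it. They meet pairwise. By the Chinese remainder theorem they have a common element. So $i,j$ are linked in $E$, which is absurd. This proves the claim.

After adding at most $s^2\le\log^2a$ elements, no pair is linked, and this persists when $K$ grows.

The last term $K^\infty$ of the derived series of $K$ is subdirect in $\prod K_i$. Suppose that its image in $K_i\times K_j$ were diagonal. Then any $g\in K$ with $\pi_i(g)=1$ would have $\pi_j(g)$ centralising $K_j$, so $\pi_j(g)=1$. By symmetry, $i,j$ would be linked. Hence (F2) gives $\prod K_i\le K$, now and at all later stages.

*Enlarging the factors.* Fix $i$, and write $K_i=\mathbf G(\tau)$. Let $T$ be generated by the socles of the groups $\pi_i\langle K,x\rangle$ for $x\in X$, and let $j$ be its level over $\tau$. The level of each $\pi_i\langle K,x\rangle$ divides $j$. So $S_i\le\mathbf G^{\tau^j}$, and therefore $T=S_i$.

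Consequently, if $K_i$ has a smaller envelope on $\mathrm{End}(U_i)$ than $S_i$, then adding a suitable element of $X$ enlarges the envelope of $K_i$. By Lemma 5.2, the two envelopes agree after $O(\log^3\dim U_i)$ additions. Do this for each $i$. Since $\prod K_i\le K$, the result follows. ∎

## 6. Classical groups of large dimension

In this section $S=\mathbf G(\sigma)$ is a classical group with natural module $V=k^n$, and $n$ exceeds a suitable absolute constant. We regard $\mathbf G$ as a subgroup of $\mathrm{PGL}(V)$, acting by conjugation on $W=\mathrm{End}(V)$. To apply §§3–4, we lift elements to the quasisimple cover of $S$ in $\mathrm{SL}(V)$.

Put $\kappa=2$ if $S=\mathrm{PSL}_n(q)$, and $\kappa=1$ otherwise. In the latter case $V\cong V^\dagger$, where the twist is the $q$-th power map for unitary groups and is trivial for the others. In every case
$$\kappa n-2\le2r\le\kappa n.\tag{3}$$

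Call $H\le S$ *natural* if it is almost simple and $V$ is a natural representation of its socle. Subfield subgroups are natural.

**Lemma 6.1.** *Let $H\le S$ be primitive. Then $H$ has a normal subgroup $E=S_1\times\dots\times S_s$, possibly trivial, with the following properties.*

- *Each $S_i$ is nonabelian simple.*
- *The restriction of $V$ to $E$ is a multiple of $U_1\otimes\dots\otimes U_s$, where $U_i$ is an irreducible projective representation of $S_i$ of dimension $a_i\ge2$. In particular, $\prod a_i$ divides $n$.*
- $\log|H:E|=O(\log^2n)$.

*Proof.* Let $\tilde H$ be the preimage of $H$ in the quasisimple cover of $S$. Let $F$ be its Fitting subgroup, $\tilde E$ the product of its components, and $E$ the image of $\tilde E$ in $H$. By primitivity, normal subgroups of $\tilde H$ act homogeneously, and abelian normal subgroups are scalar. This gives the first two properties.

If $F$ had nilpotency class $c\ge3$, then $\gamma_{c-1}(F)$ would be abelian, normal and noncentral. So $F/Z(F)$ is abelian, and $Z(F)$ is scalar. Coset representatives of $Z(F)$ in $F$ are eigenvectors for $F$ on $W$ with distinct characters. Thus $|F:Z(F)|\le n^2$. It follows that $F$ has at most $n^{O(\log n)}$ automorphisms fixing $Z(F)$ pointwise.

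The image of $\tilde H$ in $\mathrm{Out}(E)$ has order at most $s!\prod_i|\mathrm{Out}_{U_i}(S_i)|$. By (1), (F7) and $|\mathrm{Out}(\mathrm{Alt}(d))|\le4$, this is at most $n^{O(\log n)}$.

Finally, the generalised Fitting subgroup $F\tilde E$ contains its centraliser. So the kernel of $\tilde H\to\mathrm{Aut}(F)\times\mathrm{Out}(E)$ is $Z(F)\tilde E$. This gives the third property. ∎

Call $S_i$ a *$p$-factor* of $H$ if it is generic of characteristic $p$. Note that if some $a_i=n$, then $H$ is almost simple with socle $S_i$.

**Lemma 6.2.** *A natural subgroup normalises no subalgebra of $W$ other than $k$ and $W$. In particular it is primitive. Each of its invariant subspaces of $W$ that is not contained in $k$ has dimension at least $n^2/5$.*

*Proof.* Let $T$ be the socle, and consider an invariant subalgebra with parameters $a,b,c$ as in Lemma 2.2. If $b>1$, then $T$ acts transitively on $b\le n$ points. If $b=1$ and $1<a<n$, then $T$ preserves a tensor decomposition of $V$. In either case $T$ has a nontrivial projective representation of dimension less than $n$, contrary to (F7).

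The quasisimple cover of $T$ has a subgroup $T_1\times T_2$ of classical groups, preserving a decomposition $V=V_1\oplus V_2$ with $\dim V_1\dim V_2\ge n^2/5$. Here $T_i$ is irreducible on $V_i$ and trivial on the other summand. Both $\mathrm{Hom}(V_1,V_2)$ and $\mathrm{Hom}(V_2,V_1)$ are simple direct summands of $W$ for this subgroup.

An invariant subspace of dimension less than $n^2/5$ projects to zero in both. So it generates a proper invariant subalgebra, which must be $k$. ∎

**Lemma 6.3.** *Suppose that $H\le S$ has the same envelope on $W$ as a natural subgroup. Then $H$ is primitive. If $H$ has a $p$-factor, then $H$ is natural.*

*Proof.* The conclusions of Lemma 6.2 about subalgebras and subspaces hold for $H$. So $H$ is irreducible and primitive.

Let $S_1$ be a $p$-factor with $t$ conjugates in $H$, so that $a_1^t\le n$. The preimages of these conjugates span a nonscalar invariant subspace of $W$ of dimension at most $ta_1^2$. If $t\ge2$, this is at most $n\log n$, which is impossible. So $t=1$, and the span is an invariant subalgebra. Hence $a_1=n$, and $H$ is almost simple with socle $S_1$.

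Suppose that $H$ is not natural. By (F7), $S_1$ has untwisted rank $O(\sqrt n)$. By (F6), the representation extends to the corresponding algebraic group. The Lie algebra of its image in $\mathrm{GL}(V)$ is a nonscalar $S_1$-invariant subspace of $W$ of dimension $O(n)$. By (1), $|H:S_1|=O(\sqrt n\log n)$. So the sum of the $H$-translates of this subspace has dimension $O(n^{3/2}\log n)$. This is less than $n^2/5$, a contradiction. ∎

Let $G$ be a subfield subgroup of $S$. Call $H\le G$ *good* if $H$ is primitive and every bilinear or quadratic form on $V$ that $H$ preserves up to scalars is also preserved up to scalars by $G$. Overgroups in $G$ of good subgroups are good.

**Lemma 6.4.** *A primitive subgroup of $G$ can be made good by adjoining at most two elements from any given generating set of $G$. A good natural subgroup is a subfield subgroup.*

*Proof.* For the first assertion, it suffices to show that a primitive group $H$ fixes at most one line of bilinear forms and at most one line of quadratic forms.

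A nonzero bilinear form on a fixed line is nondegenerate. Two such forms differ by an operator that $H$ normalises up to scalars. The eigenspaces of this operator are permuted by $H$, so by primitivity it is scalar.

A nonzero quadratic form on a fixed line has nonzero polarisation. Otherwise it would be the square of a linear form with invariant kernel. Two such forms have proportional polarisations, and hence the same multiplier. So some nontrivial linear combination of them is preserved up to scalars and has zero polarisation. This combination must vanish.

For the second assertion, let $T$ be the socle of a good natural subgroup $H$. Then $T=\mathbf H(\tau)$, where $\mathbf H\le\mathrm{PGL}(V)$ is the connected classical group defined by the bilinear and quadratic forms that $T$ preserves. (There are none if $T$ is linear or unitary.) By the uniqueness just proved, $H$ preserves these forms up to scalars, and hence so does $G$. Since $T\le\mathrm{soc}(G)$, the groups $T$ and $\mathrm{soc}(G)$ preserve the same forms. Thus $\mathbf H=\mathbf G$. ∎

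For a generic group $T$, let $r(T)$ be its BN-rank. Let $n(T)$ be the least dimension of a nontrivial projective representation of $T$ in its defining characteristic. In the next two lemmas we assume, for some $C\ge0$, the inductive hypothesis
$$m_0(T)\le2r(T)+C\log n(T)\quad\text{for all generic }T\text{ with }|T|<|S|.\tag{4}$$
The lower bound required of $n$ will not depend on $C$. Put
$$\beta=\max\{\,n+1,\ 0.6\kappa n+C\log n\,\}.$$

**Lemma 6.5.** *Let $H\le S$ be primitive and not natural. Every generating set of $H$ has a subset of size at most $\beta$ that generates a subgroup with the same envelope on $W$ as $H$. If $H$ has no $p$-factor, then $m(H)\le\beta$.*

*Proof.* Use the notation of Lemma 6.1. If $a_1=n$ and $S_1=\mathrm{Alt}(d)$, then $m(H)\le d-1\le n+1$ by (F1) and (F7). Exclude this case from now on.

Let $N$ be the product of the $p$-factors, and let $I$ be the set of their indices. By Lemmas 2.1 and 6.1,
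$$m(H/N)\le O(\log^2n)+\sum_{i\notin I}m(S_i).$$
Apply Proposition 5.3 to the generating set of $N$ supplied by Lemma 2.1. This gives a subset with the required envelope, of size at most
$$\sum_{i\in I}m_0(S_i)+\sum_{i\notin I}m(S_i)+O(\log^3n).\tag{5}$$
If $I$ is empty, then (5) bounds $m(H)$ itself. It remains to show that (5) is at most $\beta$.

If $a_1=n$, then (4) and (F7) bound (5) by $O(\sqrt n)+C\log n$, because $H$ is not natural.

Otherwise all $a_i\le n/2$. Since $a_i\ge2$ and $\prod a_i\le n$, we get $\sum a_i\le n/2+2$.

For $i\notin I$, (F1) and (F7) give $m(S_i)\le a_i+O(1)$.

For $i\in I$, we claim that $2r(S_i)\le\kappa a_i+O(1)$. If $U_i$ is not natural, this follows from (F7). If $U_i$ is natural, then $2r(S_i)\le a_i$ unless $S_i$ is linear of dimension $a_i\ge3$. In that case $2r(S_i)<2a_i$, and (F6) gives $U_i\not\cong U_i^\dagger$. Since $V$ restricts to a multiple of $U_i$, this forces $\kappa=2$. The claim follows.

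By (4), the quantity (5) is therefore at most $\kappa n/2+C\log n+O(\log^3n)$. This is at most $\beta$. ∎

**Lemma 6.6.** *Under hypothesis (4), $m_0(S)\le\max\{\kappa n+14,\ \beta+3\}$.*

*Proof.* Let $X\subseteq S$ be minimal subject to generating a subfield subgroup, and put $G=\langle X\rangle$. It suffices to bound $|X|$. Suppose that $|X|$ exceeds the stated bound. For $x\in X$, put $H_x=\langle X\setminus\{x\}\rangle$. By minimality and Lemma 6.4, no $H_x$ is both good and natural.

The group $G$ is primitive by Lemma 6.2. By Proposition 4.3 and Lemma 6.4, some subset of $X$ of size at most $\kappa n+14$ generates a good subgroup. Choose $x\in X$ outside this subset. Then $H_x$ is good, so it is primitive and not natural.

By Lemma 6.5, there is $Z\subseteq X\setminus\{x\}$ with $|Z|\le\beta$ such that $\langle Z\rangle$ and $H_x$ have the same envelope on $W$. Then $\langle Z,x\rangle$ and $G$ have the same envelope. By Lemmas 6.3 and 6.4, adjoining at most two further elements of $X$ makes $\langle Z,x\rangle$ good.

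We have now selected at most $\beta+3$ elements, so we can choose $y\in X$ outside them. The group $H_y$ is good, and hence not natural. It has the same envelope as $G$, so by Lemma 6.3 it has no $p$-factor. But $X\setminus\{y\}$ is a minimal generating set of $H_y$. Lemma 6.5 gives $|X|-1\le\beta$, a contradiction. ∎

## 7. Proofs of Theorem A and Corollary C

**Theorem 7.1.** *Every generic group $S$ satisfies $m_0(S)\le2r+O(1)$. If $r$ is sufficiently large, then $m_0(S)\le2r+16$.*

*Proof.* Fix an absolute constant $n_0\ge20$ such that §6 applies for $n\ge n_0$. By Lemma 5.1, there is $C\ge16$ such that $m_0(S)\le C$ whenever $S$ is not classical of dimension at least $n_0$.

If $S$ is classical of dimension $n\ge n_0$ and (4) holds, then Lemma 6.6 and (3) give
$$m_0(S)\le\max\{2r+16,\ 0.6\kappa n+C\log n+3\}\le2r+C\log n.\tag{6}$$
Here $n=n(S)$. So by induction on $|S|$, hypothesis (4) always holds, and therefore so does (6).

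Once $n$ is large in terms of $C$, the maximum in (6) is $2r+16$. Lemma 5.1 covers the remaining ranks. ∎

### The upper bound in Theorem A

We may assume that $S$ is generic. From a generating set $X$, choose at most $m_0(S)$ elements that generate a subfield subgroup $K$, with socle $\mathbf G(\tau)$. By (F3), $S=\mathbf G(\tau^e)$ for some $e$. Comparing $p$-parts of orders gives $e\mid2f$, and $e\mid f$ if $\bar r>4$.

Every proper overgroup of $K$ in $S$ has level a proper divisor of $e$. So it lies in one of the proper subgroups
$$M_\ell=S\cap\mathbf G^{\tau^{e/\ell}},\qquad \ell\mid e,\ \ell\text{ prime}.\tag{7}$$
For each such $\ell$, adjoin an element of $X\setminus M_\ell$. The result generates $S$, and it has size at most $m_0(S)+\omega(e)$. Theorem 7.1 now gives both upper bounds. ∎

### The lower bound in Theorem A

We adapt Harper's construction [Ha] so that it includes the twisted groups. Call a family of subgroups *irredundant* if it generates $S$ but no proper subfamily does. An irredundant family of $t$ subgroups gives $m(S)\ge t$. Indeed, a minimal generating subset of its union must contain, for each member, an element lying in that member only.

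Fix a large absolute constant $c_1\ge2$. Obtain $e$ from $f$ by removing the full powers of its $c_1$ smallest prime divisors, or of all of them if there are fewer. Then $e$ is coprime to $6$, and $\omega(e)\ge\omega(f)-c_1$.

We can write $\sigma=\tau^e$, as follows. If $\sigma=\phi^f\gamma$, with $\phi$ the standard Frobenius map and $\gamma$ a graph automorphism of order at most $3$, take $\tau=\phi^{f/e}\gamma^e$. If $\sigma$ is the $f$-th power of a special isogeny, take its $(f/e)$-th power. In both cases $\tau$ has $r$ orbits on the simple roots. If $e>1$, then $\mathbf G(\tau)$ is generic and $q_\tau>3$, by the choice of $c_1$.

Let $\mathbf T$ be the standard maximal torus. Consider the family consisting of

- the $2r$ root subgroups of $\mathbf G(\tau)$ belonging to the simple roots of its BN-pair and their negatives;
- for each prime $\ell\mid e$, the group $T_\ell=\mathbf T\cap\mathbf G(\tau^{e_\ell})$, where $e_\ell$ is the $\ell$-part of $e$.

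If a root subgroup is omitted, the rest lie in a proper parabolic subgroup. If $T_\ell$ is omitted, the rest lie in $\mathbf G(\tau^{e/e_\ell})$.

It remains to show that the family generates $S$. The root subgroups generate $\mathbf G(\tau)$, so assume $e>1$. Let $j$ be the level of the group generated by the family. Suppose that $e_\ell\nmid j$ for some $\ell$, and put $g=\gcd(j,e_\ell)$ and $Q=q_\tau^g$. Then $T_\ell\le\mathbf T^{\tau^g}$ and $e_\ell\ge2g$. The standard bounds for orders of tori give
$$\frac{(Q^2-1)^{\bar r}}{\bar r+1}\le|T_\ell|\le(Q+1)^{\bar r}.$$
This is impossible for $Q>3$. So $j=e$, the family is irredundant, and $m(S)\ge2r+\omega(f)-c_1$. ∎

### Proof of Corollary C

(1) Suppose first that $S$ is generic and $t\ge m_0(S)+3$. In a generating $t$-tuple, choose $m_0(S)$ entries that generate a subfield subgroup $K$, and define $M_\ell$ by (7). Let $x$ be the entry in one further position. Let $L\ge K$ be generated by the entries in all positions except that one, and let $j$ be its level.

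If $L\le M_\ell$, then $x\notin M_\ell$, so $gx\notin M_\ell$ for every $g\in L$.

If $L\not\le M_\ell$, then $\ell\mid j$ and $L\cap M_\ell\le\mathbf G^{\tau^{j/\ell}}$. Comparing $p$-parts gives
$$|L:L\cap M_\ell|\ge|\mathbf G(\tau)|_p^{\,j-j/\ell}\ge4^{\ell-1}.$$
The set of $g\in L$ with $gx\in M_\ell$ is empty or a coset of $L\cap M_\ell$.

Since $\sum_\ell4^{1-\ell}<1$, some $g\in L$ satisfies $\langle K,gx\rangle=S$. Replacing $x$ by $gx$ connects our tuple to one in which $t-2$ entries generate $S$. For the finitely many nongeneric groups, every tuple has this property once $t\ge m(S)+2$.

Fix a generating pair $a,b$ of $S$. We can change the two spare entries to $a$ and $b$, and then all the others to $1$. Finally, moves of the form $(a,1)\to(a,a)\to(1,a)$ bring the tuple to $(a,b,1,\dots,1)$. So $\Gamma_t(S)$ is connected, and Theorem 7.1 gives the stated range of $t$.

(2) By [CV, Theorem 1.2], both quantities are at most $\limsup_p m(\tilde{\mathbf G}(\mathbb F_p))$, where $\tilde{\mathbf G}$ is the split simply connected group of the same type. A quasisimple group has the same value of $m$ as its simple quotient, so Theorem A gives the upper bound. For the lower bound, take the $2r$ elements $x_{\pm\alpha}(1)$ with $\alpha$ simple. They generate a Zariski-dense subgroup, and any proper subset of them lies in a proper parabolic subgroup. ∎

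## 8. Proof of Theorem B

Let $S$ be a nonabelian simple group and $\ell$ a prime. Let $R$ be a Sylow $\ell$-subgroup of $\mathrm{Aut}(S)$. Let $\eta_\ell(S)$ be the rank of the restriction map
$$\mathrm{Hom}(R,\mathbb F_\ell)\to\mathrm{Hom}(R\cap S,\mathbb F_\ell),$$
and put $\delta^*(S)=\sum_\ell\eta_\ell(S)$.

If $\ell\nmid|\mathrm{Out}(S)|$, then $\eta_\ell(S)=d(R)$. Tate's theorem [Hu, IV.4.7] says that if $R\cap S$ lies in the Frattini subgroup of $R$, then $S$ has a normal $\ell$-complement. So $\eta_\ell(S)\ge1$ whenever $\ell$ divides $|S|$, and
$$\delta^*(S)\ge\omega(|S|).\tag{8}$$

The reduction in [LMS] requires an exponent of at least $2$. The following one is linear. It builds on Lucchini's analysis of chief factors [Lu], and on the use of Tate's theorem and Sylow orbits in [LMS].

**Proposition 8.1.** *Let $c\ge1$. If $m(S)\le c\,\delta^*(S)$ for every nonabelian composition factor $S$ of $G$, then $m(G)\le c\,\delta(G)$.*

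*Proof.* Let $N$ be a minimal normal subgroup of $G$. By induction, it suffices to prove that
$$m(G)-m(G/N)\le c\,(\delta(G)-\delta(G/N)).$$
For a Sylow $\ell$-subgroup $P$ of $G$, the difference $d(P)-d(PN/N)$ is the rank of the restriction map $\mathrm{Hom}(P,\mathbb F_\ell)\to\mathrm{Hom}(P\cap N,\mathbb F_\ell)$.

Suppose that $N$ is abelian. If $N$ lies in the Frattini subgroup, then $m(G)=m(G/N)$. Otherwise $N$ is complemented in $G$, and hence in a Sylow subgroup containing it. So $\delta(G)\ge\delta(G/N)+1$. Every proper supplement to $N$ is a maximal subgroup, so $m(G)\le m(G/N)+1$.

Now suppose that $N=S_1\times\dots\times S_t$, with each $S_i\cong S$ nonabelian. Apply Lemma 2.1 to a minimal generating set of size $m(G)$. Choose $Z$ with $|Z|\le m(S)$ such that $N_Z$ projects onto $S_1$. Since $\langle Y\rangle$ normalises $N_Z$ and permutes the factors transitively, $N_Z$ is subdirect.

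By (F2), $N_Z$ corresponds to a $G$-invariant partition of the factors. While $N_Z\ne N$, adding a suitable generator to $Z$ enlarges $N_Z$ and properly refines the partition. If this happens $\lambda$ times, then
$$m(G)-m(G/N)\le m(S)+\lambda.\tag{9}$$

Let $o_\ell$ be the number of orbits of a Sylow $\ell$-subgroup of $G$ on the factors. Each refinement splits every part into the same number $b\ge2$ of parts. It does not decrease the number of orbits of any Sylow subgroup on the parts. It strictly increases this number for every prime $\ell$ such that $b$ is not a power of $\ell$, and some such prime divides $|S|$. Therefore
$$\lambda\le\sum_{\ell\mid|S|}(o_\ell-1).\tag{10}$$

We claim that $d(P)-d(PN/N)\ge o_\ell\,\eta_\ell(S)$. Take one factor $S_i$ from each $P$-orbit. Conjugation maps $N_P(S_i)$ into a Sylow $\ell$-subgroup $R$ of $\mathrm{Aut}(S_i)$. It maps $P\cap S_i$ onto $R\cap S_i$, and it kills $P\cap S_j$ for $j\neq i$.

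Pull back any $\chi\in\mathrm{Hom}(R,\mathbb F_\ell)$ to $N_P(S_i)$, and transfer it to $P$. On $P\cap N$ the transfer is
$$g\mapsto\sum_u\chi(ugu^{-1}),$$
where $u$ runs over representatives of the right cosets of $N_P(S_i)$ in $P$. It agrees with $\chi$ on $P\cap S_i$, and it vanishes on $P\cap S_j$ for every $S_j$ outside the orbit of $S_i$. So each orbit contributes $\eta_\ell(S)$ linearly independent restrictions, and the claim follows.

Summing over $\ell$ and using (10) gives
$$\delta(G)-\delta(G/N)\ge\sum_{\ell\mid|S|}o_\ell\,\eta_\ell(S)\ge\delta^*(S)+\lambda.$$
Together with (9), this completes the proof. ∎

**Lemma 8.2.**

1. $m(\mathrm{Alt}(n))\le(1/\ln2+o(1))\,\delta^*(\mathrm{Alt}(n))$.
2. *There is an absolute constant $c_2$ such that $m(S)\le\max\{\delta^*(S),c_2\}$ for every nonabelian simple group $S$ that is not alternating.*

*Proof.* (1) The outer automorphism group is a $2$-group. A Sylow $2$-subgroup of $\mathrm{Sym}(n)$ is generated by $O(\log^2n)$ elements. So by [LMS, Theorem 5.1],
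$$\delta^*(\mathrm{Alt}(n))\ge\delta(\mathrm{Sym}(n))-O(\log^2n)=(\ln2+o(1))n.$$
Now apply (F1).

(2) We may assume that $S$ is of Lie type over $\mathbb F_q$, with $q=p^f$. Every odd prime divisor of $q-1$ divides $|S|$. By Zsigmondy's theorem, $p^d-1$ has a primitive prime divisor for each $d\notin\{1,2,6\}$, and this prime is congruent to $1$ modulo $d$. Taking $d\mid f$, we see that the primes dividing $q-1$ contribute at least $2^{\omega(f)}-3$ to $\delta^*(S)$.

Suppose that $S$ is classical of large dimension $n$. For each multiple $d$ of $4$ with $\sqrt n<d\le n$, let $\ell_d$ be a primitive prime divisor of $p^{df}-1$. These primes are distinct. None divides $6f(q^2-1)$, so none divides $|\mathrm{Out}(S)|$.

Since $\ell_d>d>n/d$, a Sylow $\ell_d$-subgroup of $S$ is abelian of rank at least $\lfloor n/d\rfloor-1$ [We]. So these primes contribute at least $\frac18n\ln n-O(n)$ to $\delta^*(S)$.

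For every group of Lie type we therefore have
$$\delta^*(S)\ge2^{\omega(f)}+\tfrac18r\ln r-O(r).$$
By Theorem A, this exceeds $m(S)$ when $r+\omega(f)$ is large. When $r+\omega(f)$ is bounded, so is $m(S)$. ∎

*Proof of Theorem B.* By Lemma 8.2 and (8), the ratio $m(S)/\delta^*(S)$ is bounded over all nonabelian simple groups. If $\omega(|S|)$ is sufficiently large, the ratio is at most $1/\ln2+\varepsilon$ for alternating groups and at most $1$ for all other groups. Each assertion now follows from Proposition 8.1. ∎
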